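\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\def\zz{\mathbb Z}
\def\wh{\widehat}
\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\si{\sigma}
\def\ka{\kappa}
\def\om{\omega}
\def\ve{\varepsilon}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cX{\mathcal X}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Remark}[thm]{Remark}

\begin{document}

\title{A direct bijective proof of the Rogers-Ramanujan identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We construct explicit bijections which prove both Rogers-Ramanujan
identities. They use no signs, no involution principle, and no
cancellation of a common factor. On partitions of~$n$, the bijections
and their inverses take $O(n^2)$ arithmetic operations.
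\end{abstract}

\maketitle

\section*{Introduction}

The first Rogers-Ramanujan identity says that $n$ has as many partitions
into parts differing by at least two as it has partitions into parts
congruent to $\pm1$ modulo~$5$. The second says the same with the
part~$1$ forbidden on one side and $\pm 1$ replaced by $\pm2$ on the
other. It is an old problem to find a rule which turns a partition of one
kind directly into a partition of the other kind (see~\cite{P2}).
The known combinatorial proofs stop short of this. The bijections of
Garsia and Milne~\cite{GM} and of Bressoud and Zeilberger~\cite{BZ} come
from the involution principle. Boulet and Pak~\cite{BP} prove the first
identity with two bijections followed by an alternating sum.
Corteel~\cite{C} gives a bijection after both sides have been multiplied
by the generating function of all partitions.

In this paper we give such a rule, for both identities. It is a
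composition of four explicit bijections between sets of unsigned objects.
Each of them is shown to be invertible without appeal to the identities,
and the number of steps is bounded in advance. To our knowledge, this is
the first bijective proof of the Rogers-Ramanujan identities which avoids
the involution principle and its variants.

The idea is simple to state. Arguments with cylindric partitions, such as
Corteel's, need one spare partition, which they consume and later return.
We find this spare partition inside the Rogers-Ramanujan partition itself,
using a bijection of Bressoud and Sylvester's proof of the Jacobi triple
product identity. What remains no longer fits an ordinary cylindric
partition. It does fit a \emph{strict} one, with entries tending to
$-\infty$, and we show that these can be taken apart by the toggles
familiar from the RSK correspondence. The sources of these tools are
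discussed in Section~\ref{sec:final}.

The paper is organized as follows. In \emph{the algebraic part} we state
the theorem and reduce it to four \emph{correspondences}. In \emph{the
combinatorial part} we construct them and work through an example. All
proofs are included, also for the classical steps. The last section
contains historical remarks and an open problem.

\bigskip

\section{The algebraic part}\label{sec:alg}

Throughout the paper we fix $a\in\{1,2\}$. The \emph{Rogers-Ramanujan
identities} are
$$
(\blacklozenge)\qquad
\sum_{k=0}^\infty \frac{t^{k^2+(a-1)k}}{(1-t)(1-t^2)\cdots(1-t^k)}
\ = \ \prod_{i=0}^\infty \frac{1}{(1-t^{5i+a})(1-t^{5i+5-a})}\,.
$$
Write $|\la|$ for the sum of the parts of a partition~$\la$. The left
side counts the set $\cR_a$ of partitions whose parts are at least~$a$
and differ by at least~$2$. The right side counts the set $\cM_a$ of
partitions into parts $\equiv\pm a \pmod 5$.

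\begin{thm}\label{thm:main}
The map $\Phi_a$ defined below is a bijection from $\cR_a$ to $\cM_a$,
and $|\Phi_a(\la)|=|\la|$. On partitions of~$n$, both $\Phi_a$ and its
inverse can be computed with $O(n^2)$ arithmetic operations on integers
of absolute value~$O(n)$.
\end{thm}

We need a few auxiliary sets. Let $\cP$ be the set of all partitions, and
let $\cB_a$ be the set of partitions into parts $\equiv 0,\pm a\pmod 5$.
Let $\cA_a$ be the set of partitions with parts
$$
2j+2a-3+4w_j \quad (1\le j\le m), \qquad\text{where } \ m\ge 0,
\quad 0\le w_1\le\dots\le w_m\,.
$$
In words, the parts are odd, and from the smallest one up they are
congruent to $2a-1,\,2a+1,\,2a-1,\ldots$ modulo~$4$.

The last set consists of infinite sequences. Put
$$
I_1=\{1,2,3,4,\ldots\},\qquad I_2=\{0,2,3,4,\ldots\}.
$$
For $\ve\in\{0,1\}$ let $g_i=-\lfloor (i+\ve)/2\rfloor$. An integer
sequence $x=(x_i)_{i\in I}$, where $I\subseteq I_a$ is infinite, is
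called \emph{staggered of type}~$\ve$ if
$$
x_i>x_j \ \text{ whenever } \ j\ge i+2, \qquad\text{and}\qquad
x_i=g_i \ \text{ for all large } i.
$$
Let $\cX_a$ be the set of staggered sequences on $I_a$, of either type.
For $x\in\cX_a$ of type~$\ve$, let $\eta\in\{0,1\}$ be the residue of
$a+\ve$ modulo~$2$, and define
$$
W(x)=\sum_{i\in I_a}(x_i-g_i), \qquad \|x\|=4W(x)+(2a-1)\eta\,.
$$
Finally, let $Q(d)=5d^2-(6-2a)d$.

The proof rests on the following four bijections.

\medskip

\noindent\textbf{(first correspondence)} \quad
$\cR_a\to\zz\times\cA_a\times\cP$, \ $\la\mapsto(c,\al,\pi)$, \ with
$$|\la| \,=\, 4c^2-2c+|\al|+4|\pi|\,.$$

\noindent\textbf{(second correspondence)} \quad
$\cA_a\times\cP\to\cX_a$, \ $(\al,\pi)\mapsto x$, \ with
$$|\al|+4|\pi| \,=\, \|x\|\,.$$

\noindent\textbf{(third correspondence)} \quad
$\cX_a\to\zz\times\cP\times\cB_a$, \ $x\mapsto(d,\wh\pi,\om)$, \ with
$$\|x\| \,=\, Q(d)+4|\wh\pi|+4|\om|\,.$$

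\noindent\textbf{(fourth correspondence)} \quad
$\zz\times\zz\times\cP\times\cB_a\to\cM_a$, \
$(c,d,\wh\pi,\om)\mapsto\mu$, \ with
$$4c^2-2c+Q(d)+4|\wh\pi|+4|\om| \,=\, |\mu|\,.$$

\smallskip

They are constructed in the next section. Given them, define $\Phi_a$ as
the composition
$$
\la \ \longmapsto \ (c,\al,\pi) \ \longmapsto \ (c,x) \ \longmapsto \
(c,d,\wh\pi,\om) \ \longmapsto \ \mu\,.
$$
This is a bijection, and the four equations give $|\mu|=|\la|$. The
running time is estimated in Section~\ref{sec:time}, which completes the
proof of Theorem~\ref{thm:main}.

It is instructive to read the composition in terms of generating
functions. Let $P(t)$, $A(t)$ and $B(t)$ count $\cP$, $\cA_a$ and $\cB_a$
by size, and let $\Theta(t)=\sum_{c\in\zz}t^{4c^2-2c}$. Then
$$
\aligned
\sum_{\la\in\cR_a}t^{|\la|} \ &= \ \Theta(t)\,P(t^4)\,A(t)
\ = \ \Theta(t)\sum_{x\in\cX_a}t^{\|x\|}\\
&= \ \Theta(t)\,P(t^4)\,B(t^4)\sum_{d\in\zz}t^{Q(d)}
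\ = \ \sum_{\mu\in\cM_a}t^{|\mu|}\,,
\endaligned
$$
which is~$(\blacklozenge)$. The factor $P(t^4)$ is the spare partition.
It is supplied by~$\la$ and ends up in~$\mu$, so it never has to be
cancelled.

\bigskip

\section{The combinatorial part}\label{sec:comb}

\subsection{Definitions}\label{sec:def} \
The parts of a partition $\rho$ are $\rho_1\ge\rho_2\ge\dots$, padded
with zeros. We write $\rho\cup\si$ for the union of the multisets of
parts, and $k\rho$ for the partition obtained by multiplying each part
by~$k$. Let $\cD$ be the set of partitions into distinct parts.

A \emph{Maya set} is a subset of $\zz$ which is bounded above and
contains all sufficiently negative integers. Every Maya set can be
written in exactly one way as
$$
S(c,\rho)=\{\rho_j-j+c \, : \, j\ge1\}, \qquad c\in\zz,\ \rho\in\cP.
$$
A Maya set $S$ is also determined by the finite sets
$U=\{u\ge0: u\in S\}$ and $V=\{v\ge1: -v\notin S\}$, which are arbitrary.
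Let $E(S)$ be the sum of the elements of $U$ plus the sum of the elements
of~$V$. For $S=S(c,\rho)$ we have
$$
(\ast)\qquad |U|-|V|=c, \qquad E(S)=c(c-1)/2+|\rho|\,.
$$
Indeed, this is clear for $\rho=\varnothing$. Adding a square to $\rho$
raises one element of $S$ by one, which preserves $|U|-|V|$ and increases
$E(S)$ by one. We use Maya sets for three classical bijections.

\smallskip

\noindent\emph{Sylvester's map.} Let $0<r<M/2$. Define $J_{M,r}(c,\rho)$
to be the partition with parts $Mu+r$ for $u\in U$ and $Mv-r$ for
$v\in V$, where $U,V$ correspond to $S(c,\rho)$. This is a bijection from
$\zz\times\cP$ onto the partitions into distinct parts
$\equiv\pm r\pmod M$. By~$(\ast)$,
$$
|J_{M,r}(c,\rho)| \,=\, Mc(c-1)/2+rc+M|\rho|\,.
$$

\smallskip

\noindent\emph{Distinct parts.} Every $\pi\in\cP$ is uniquely of the form
$\rho\cup\rho\cup\si$ with $\rho\in\cP$ and $\si\in\cD$. Put
$$
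D(c,\pi)=J_{4,1}(c,\rho)\cup 2\si\,.
$$
The two terms are the odd and the even parts of an arbitrary element
of~$\cD$. Thus $D:\zz\times\cP\to\cD$ is a bijection, and
$|D(c,\pi)|=2c^2-c+2|\pi|$.

\smallskip

\noindent\emph{Core and quotient.} For $\ka\in\cP$ and $S=S(0,\ka)$, define
$b\in\zz$ and $\rho^0,\rho^1\in\cP$ by
$$
S_0:=\{s:2s\in S\}=S(b,\rho^0),\qquad
S_1:=\{s:2s+1\in S\}=S(-b,\rho^1)\,.
$$
The map $\ka\mapsto(b,\rho^0,\rho^1)$ is a bijection from $\cP$ to
$\zz\times\cP\times\cP$. Color the square in row~$i$ and column~$j$ of
the Young diagram of $\ka$ black if $i+j$ is even, and white otherwise.
Let $\ka^\bullet$ and $\ka^\circ$ be the numbers of black and white
squares. With $z=|\rho^0|+|\rho^1|$ we have
$$
(\ast\ast)\qquad \ka^\bullet=b^2+z,\qquad \ka^\circ=b^2-b+z\,.
$$
To see this, note that adding the square $(i,j)$ moves an element of $S$
from $j-i-1$ to $j-i$. Hence $\ka^\bullet-\ka^\circ=b$. Also,
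$(\ast)$ gives $|\ka|=E(S)=2E(S_0)+2E(S_1)-b=2b^2-b+2z$.

\smallskip

For staggered sequences of type $\ve$ we use the function
$$
f(u,i)=\left\lceil \frac{u-i-\ve}{2}\right\rceil .
$$
It is weakly increasing in $u$ and weakly decreasing in~$i$, and
$$
f(0,i)=g_i,\qquad f(u,i+2)=f(u,i)-1,\qquad f(u,i)+f(u,i+1)=u-i-\ve\,.
$$
Moreover, $f(u,i)-g_i$ equals $\lceil u/2\rceil$ if $i+\ve$ is even and
$\lfloor u/2\rfloor$ if $i+\ve$ is odd.

\medskip

\subsection{Proof of the first correspondence} \
Let $\la\in\cR_a$. We produce $(c,\al,\pi)$ in three steps.

\begin{enumerate}
\item
List the parts of $\la$ in increasing order and subtract $0,2,4,\ldots$
from them. Let $o_1\le\dots\le o_m$ be the odd results and
$e_1\le\dots\le e_l$ the even results.
\item
Put $o_0=2a-1$ and write $o_j-o_{j-1}=4u_j+2v_j$, with $u_j\ge0$ and
$v_j\in\{0,1\}$. Let $\al\in\cA_a$ be given by $w_j=u_1+\dots+u_j$ for
$1\le j\le m$. Let $\be$ have the parts
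$$
m+1-j \quad (1\le j\le m,\ v_j=1)
\qquad\text{and}\qquad e_j/2+m+j-1\quad(1\le j\le l).
$$
\item
Let $(c,\pi)=D^{-1}(\be)$.
\end{enumerate}

\begin{lemma}
The map $\la\mapsto(c,\al,\pi)$ is a bijection from $\cR_a$ to
$\zz\times\cA_a\times\cP$, and $|\la|=4c^2-2c+|\al|+4|\pi|$.
\end{lemma}

\begin{proof}
The first step is a bijection from $\cR_a$ onto the finite multisets of
integers $\ge a$. Thus the $o_j$ are arbitrary odd numbers $\ge 2a-1$,
and the $e_j$ are arbitrary positive even numbers. For a fixed~$m$, the
$u_j$ encode an arbitrary $\al\in\cA_a$ with $m$ parts, the $v_j$ encode
an arbitrary set of parts $\le m$, and the $e_j$ encode an arbitrary
finite set of parts $>m$. Since $m$ is the number of parts of $\al$, the
map $\la\mapsto(\al,\be)$ is a bijection onto $\cA_a\times\cD$.

From $o_j=2a-1+4w_j+2(v_1+\dots+v_j)$ we get
$$
|\la|=\sum_{j=1}^m(o_j+2j-2)+\sum_{j=1}^l(e_j+2m+2j-2)=|\al|+2|\be|\,.
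$$
It remains to recall that $|\be|=2c^2-c+2|\pi|$.
\end{proof}

\medskip

\subsection{Proof of the second correspondence} \
Consider tilings of $\{a,a+1,\ldots\}$ by \emph{dominoes} $\{i,i+1\}$ and
finitely many \emph{monomers} $\{i\}$. The monomers of such a tiling are
at positions $j+a-1+2w_j$, where $0\le w_1\le\dots\le w_m$ are arbitrary.
So we may identify $\cA_a$ with the set of tilings, a part $2i-1$
corresponding to a monomer at~$i$. For $a=2$ we add the tile $\{0\}$,
which does not count as a monomer. In both cases we now have a tiling
of~$I_a$.

Let $\al\in\cA_a$ have $m$ parts, and let $\pi\in\cP$. Choose
$\ve\equiv m+a\pmod 2$, and define $x$ as follows.

\begin{enumerate}
\item
For $i\in I_a$ let $\nu_i$ be the number of monomers at positions
$\ge i$, and put $y^0_i=f(\nu_i,i)$.
\item
Obtain $y$ by adding $\pi_1,\pi_2,\ldots$ to the successive entries
of~$y^0$.
\item
Obtain $x$ from $y$ by exchanging the two entries on every domino.
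\end{enumerate}

\begin{lemma}
The map $(\al,\pi)\mapsto x$ is a bijection from $\cA_a\times\cP$ to
$\cX_a$, and $\|x\|=|\al|+4|\pi|$.
\end{lemma}

\begin{proof}
We show in turn that

\smallskip
\textbf{(1)} \ $y^0$ is constant on tiles and drops by one from each tile
to the next,

\textbf{(2)} \ $x$ is staggered of type $\ve$, \qquad
\textbf{(3)} \ the map is invertible, \quad and

\textbf{(4)} \ $\|x\|=|\al|+4|\pi|$.

\medskip

\noindent\textbf{(1)} \
At the first position $i$ of $I_a$ we have $\nu_i=m$ and
$i\equiv a\pmod 2$, so $\nu_i-i-\ve$ is even. From the first position of
any tile to the first position of the next, this number decreases by
exactly~$2$. At the second position of a domino it is one less than at
the first, and the ceiling in $f$ makes the two values of $y^0$ equal.

\medskip

\noindent\textbf{(2)} \
By \textbf{(1)}, the sequence $y$ is weakly decreasing, and its entries
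on any tile exceed its entries on all later tiles. The latter property
passes to~$x$. Positions $i$ and $j\ge i+2$ lie in different tiles, so
$x_i>x_j$. Far to the right we have $y=y^0=g$, which is constant on
dominoes, so $x=g$ there.

\medskip

\noindent\textbf{(3)} \
In the sequence just constructed, $x_i\le x_{i+1}$ holds exactly when
$\{i,i+1\}$ is a domino. Conversely, let $x\in\cX_a$ have type~$\ve$, and
declare $\{i,i+1\}\subset I_a$ a domino if $x_i\le x_{i+1}$. These
dominoes are disjoint because $x_i>x_{i+2}$. For large $i$, the pair
$\{i,i+1\}$ is a domino exactly when $i+\ve$ is even. We therefore obtain
a tiling with a finite number $m$ of monomers, and $m+a\equiv\ve\pmod2$.
This determines $\al$ and~$y^0$.

Exchange the entries of $x$ on every domino and call the result~$y$.
Then $y$ is weakly decreasing on each domino, and its entries on any tile
exceed those on all later tiles. By~\textbf{(1)}, the difference $y-y^0$
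is weakly decreasing. It is eventually zero, so it is a partition~$\pi$.
The two constructions are inverse to each other.

\medskip

\noindent\textbf{(4)} \
Since $W(x)=W(y^0)+|\pi|$, we need only show that $\|y^0\|=|\al|$.
Write $[\,\cdot\,]$ for $1$ or $0$ according to whether a statement
holds. By the proof of~\textbf{(1)},
$$
2(y^0_i-g_i) \,=\, \nu_i+[\,i\text{ is the second position of a
domino}\,]-[\,i+\ve\text{ is odd}\,]\,.
$$
Take a large $L$ with $L+\ve$ even, and sum over $i\in I_a$ with $i<L$.
A monomer at $j$ is counted by exactly $j$ of the $\nu_i$, so the first
term contributes $(|\al|+m)/2$. The second contributes $(L-a-m)/2$. The
number of $i$ with $i+\ve$ odd is
$$
\frac{L-1}{2},\qquad \frac L2,\qquad \frac{L-2}{2},\qquad \frac{L+1}{2}
$$
for $(a,\ve)=(1,1),\,(1,0),\,(2,0),\,(2,1)$, respectively. In each case
it equals $\bigl(L-a+(2a-1)\eta\bigr)/2$. Hence
$4W(y^0)=|\al|-(2a-1)\eta$.
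\end{proof}

\medskip

\subsection{Proof of the third correspondence} \
Fix the type $\ve$. For $k\in I_a$, let $x$ be a staggered sequence on
$\{i\in I_a:i\ge k\}$. The \emph{toggle} $T_k$ records the number
$$
p_k \,=\, x_k-\max(x_{k+2},x_{k+3})-1,
$$
deletes $x_k$, and for $i=k+5,\,k+10,\ldots$ replaces $x_i$ by
$$
(\dag)\qquad \min(x_{i-3},x_{i-2})+\max(x_{i+2},x_{i+3})-x_i\,.
$$
All other entries stay as they are.

For $K\ge2$ and $\ka\in\cP$, cut $\{K,K+1,\ldots\}$ into consecutive
\emph{blocks} of five positions, numbered $1,2,\ldots$ Define the
\emph{frozen sequence} $F^K(\ka)$ to have the entry $f(\ka_j,i)$ at each
position $i$ of the $j$th block. It is staggered, since $f$ is monotone
and $f(u,i+2)<f(u,i)$.

Define the \emph{hook lengths} $h_k$, for $k\in I_a$, by the rule
$h_{k+6}=h_k+5$ and the initial values
$$
a=1:\quad
\begin{array}{c|cccccc} k&1&2&3&4&5&6\\ \hline h_k&1&1&2&3&4&4\end{array}
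\qquad\quad
a=2:\quad
\begin{array}{c|cccccc} k&0&2&3&4&5&7\\ \hline h_k&1&2&2&3&3&4\end{array}
$$
We can now describe the image $(d,\wh\pi,\om)$ of a sequence $x\in\cX_a$.

\begin{enumerate}
\item
Take any $K\ge2$ with $K>2W(x)$. Apply the toggles $T_k$ for $k\in I_a$,
$k<K$, in increasing order, recording the numbers $p_k$. The result is a
frozen sequence $F^K(\ka)$.
\item
Let $(b,\rho^0,\rho^1)$ be the core and quotient data of~$\ka$. Put
$d=2b$ if $\eta=0$, and $d=1-2b$ if $\eta=1$.
\item
Start with $\wh\pi=5\rho^0$ and $\om=5\rho^1$. For each $k$, insert $p_k$
parts equal to $h_k$ into $\om$ if $k\equiv2\pmod3$, and into $\wh\pi$
otherwise.
\end{enumerate}

\begin{Remark}{\rm
The map $(i,j)\mapsto 2i+3j$ identifies the cylinder $\zz^2/\zz(3,-2)$
with~$\zz$. In this picture, a staggered sequence is an array on half of
the cylinder with strictly decreasing rows and columns. Its five
diagonals are the residue classes modulo~$5$, and $T_k$ removes a corner
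and reflects the rest of the diagonal through that corner. This is where
the modulus~$5$ comes from.
}\end{Remark}

\begin{lemma}\label{lem:toggle}
The map $x\mapsto(d,\wh\pi,\om)$ is well defined and does not depend
on~$K$. It is a bijection from $\cX_a$ to $\zz\times\cP\times\cB_a$, and
$\|x\|=Q(d)+4|\wh\pi|+4|\om|$.
\end{lemma}

\begin{proof}
Imagine applying the toggles $T_k$ for \emph{all} $k\in I_a$ in
increasing order. Let $x^{(k)}$ be the sequence just before $T_k$ is
applied. The argument has six parts:

\smallskip
\textbf{(1)} \ each toggle is a bijection,

\textbf{(2)} \ toggles take frozen sequences to frozen sequences,

\textbf{(3)} \ the diagonal sums satisfy a linear recurrence,

\textbf{(4)} \ every sequence freezes, and $x\mapsto(p,\ka)$ is a
bijection,

\textbf{(5)} \ we express $W(x)$ in terms of $p$ and $\ka$, and

\textbf{(6)} \ we pass from $(\ve,p,\ka)$ to $(d,\wh\pi,\om)$.

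\medskip

\noindent\textbf{(1)} \
The index sets on which we work are closed under adding $2$ and~$3$, and
every integer $\ge2$ is a sum of $2$'s and $3$'s. So the inequalities
defining a staggered sequence reduce to $x_i>x_{i+2}$ and $x_i>x_{i+3}$.
Those involving $x_k$ say precisely that $p_k\ge0$. For $i=k+5j$ with
$j\ge1$, those involving $x_i$ say that
$$
\max(x_{i+2},x_{i+3}) \,<\, x_i \,<\, \min(x_{i-3},x_{i-2})\,.
$$
The four entries in the bounds exist and are not affected by $T_k$, and
$(\dag)$ is the reflection of this interval. The sequence $g$ is fixed by
$(\dag)$, as the two bounds are then $g_i-1$ and $g_i+1$. Therefore $T_k$
is a bijection from the staggered sequences of type $\ve$ on
$\{i\in I_a:i\ge k\}$ to the pairs consisting of an integer $p_k\ge 0$
and a staggered sequence of type $\ve$ on $\{i\in I_a:i>k\}$. To invert
it, apply $(\dag)$ again and restore $x_k$ from~$p_k$.

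\medskip

\noindent\textbf{(2)} \
Apply $T_K$ to $F^K(\ka)$. We have $p_K=f(\ka_1,K)-f(\ka_1,K+2)-1=0$.
For $i=K+5j$ with $j\ge1$, the positions $i-3,i-2$ are in block $j$, and
$i,i+2,i+3$ are in block $j+1$. The new entry at $i$ is
$$
f(\ka_j,i-2)+f(\ka_{j+1},i+2)-f(\ka_{j+1},i) \,=\, f(\ka_j,i)\,.
$$
Thus $T_K$ records $0$ and turns $F^K(\ka)$ into $F^{K+1}(\ka)$.

\medskip

\noindent\textbf{(3)} \
For $k\in I_a$ define the \emph{diagonal sum}
$$
s_k \,=\, \sum_{j\ge0}\bigl(x^{(k)}_{k+5j}-g_{k+5j}\bigr)\,.
$$
Its terms are nonnegative: in a staggered sequence, $x_i-g_i$ weakly
decreases when $i$ increases by~$2$, and is eventually zero. A toggle
affects only one residue class modulo~$5$. Hence, if $l\in I_a$ is the
smallest position of $x^{(k)}$ in its residue class, then $s_l$ can be
computed from $x^{(k)}$ in place of~$x^{(l)}$. In particular, $s_{k+2}$
and $s_{k+3}$ can be computed from $x^{(k)}$, and $s_{k+5}$ from the
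sequence $x'$ obtained from $x^{(k)}$ by~$T_k$.

Let $M_j$ and $m_j$ be the larger and the smaller of $x^{(k)}_{k+5j+2}$
and $x^{(k)}_{k+5j+3}$. Then
$$
x^{(k)}_k=M_0+1+p_k\,,\qquad
x^{(k)}_{k+5j}+x'_{k+5j}=m_{j-1}+M_j\quad(j\ge1)\,.
$$
Subtract the same equations for the sequence $g$, for which $p_k=0$, and
add up over~$j$. Only finitely many terms are nonzero, and we get
$$
(\ddag)\qquad s_k+s_{k+5} \,=\, p_k+s_{k+2}+s_{k+3}\,.
$$

\medskip

\noindent\textbf{(4)} \
Put
$$
\de_k \,=\, s_k-s_{k+2} \,=\,
\sum_{j\ge0}\bigl(x^{(k)}_{k+5j}-x^{(k)}_{k+5j+2}-1\bigr)\,.
$$
All terms of this sum are nonnegative. So the nonnegative integers $s_k$
weakly decrease along each parity class, and $\de_k=0$ for large~$k$.
Equation $(\ddag)$ reads $p_k=\de_k-\de_{k+3}$. It follows that $p_k=0$
for large~$k$, and that
$$
\de_k \,=\, p_k+p_{k+3}+p_{k+6}+\dots
$$

Suppose $K\ge2$ is such that $p_k=0$ for all $k\ge K$. Then
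$\de_K=\de_{K+1}=\de_{K+2}=0$. These three numbers can be computed from
$x^{(K)}$, so $x^{(K)}_{i+2}=x^{(K)}_i-1$ whenever $i\ge K$ and
$i\equiv K,K+1,K+2\pmod5$. Consequently, the $j$th block of $x^{(K)}$ has
the form
$$
(u,\ v,\ u-1,\ v-1,\ u-2)\,.
$$
Here $u>v-1$ and $v>u-2$, so $v\in\{u-1,u\}$. Let $i_0$ be the first
position of the block and put $\ka_j=u+v+i_0+\ve$. Then the entries of
the block are $f(\ka_j,i)$. If the next block begins with $u',v'$, then
$u'<v-1$ and $v'<u-2$. Thus $u'+v'\le u+v-5$, that is,
$\ka_{j+1}\le\ka_j$. Also $\ka_j=0$ for large~$j$. We conclude that $\ka$
is a partition and $x^{(K)}=F^K(\ka)$. By~\textbf{(2)}, this partition
does not depend on~$K$.

Conversely, take any $\ka\in\cP$ and any finitely supported family
$p=(p_k)_{k\in I_a}$ of nonnegative integers. Choose $K\ge2$ beyond the
support of~$p$. By~\textbf{(1)}, we can start from $F^K(\ka)$ and undo
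the toggles $T_k$, $k<K$, in exactly one way so that they record the
given~$p_k$. By~\textbf{(2)}, the later toggles record zeros and the
result does not depend on~$K$. Hence $x\mapsto(p,\ka)$ is a bijection
from the sequences of type $\ve$ in $\cX_a$ onto all such pairs.

\medskip

\noindent\textbf{(5)} \
For large $k$ we have $x^{(k)}=F^k(\ka)$. If $k+\ve$ is even, this gives
$$
s_k \,=\, \lceil\ka_1/2\rceil+\lfloor\ka_2/2\rfloor
+\lceil\ka_3/2\rceil+\dots \,=\, \ka^\bullet,
$$
and if $k+\ve$ is odd it gives $s_k=\ka^\circ$. Summing
$\de_l+\de_{l+2}+\dots$, we find for every $l\in I_a$ that
$$
s_l \,=\, \sum_{k\in I_a}N(k-l)\,p_k \ + \
\begin{cases}\ka^\bullet& \text{if $l+\ve$ is even,}\\
\ka^\circ&\text{if $l+\ve$ is odd,}\end{cases}
$$
where $N(n)$ is the number of ways to write $n=2i+3j$ with $i,j\ge0$.

Let $L_a$ consist of the smallest element of $I_a$ in each residue class
modulo~$5$, so that $L_1=\{1,2,3,4,5\}$ and $L_2=\{0,2,3,4,6\}$. By
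\textbf{(3)}, we have $W(x)=\sum_{l\in L_a}s_l$. We claim that
$$
\sum_{l\in L_a}N(k-l) \,=\, h_k\qquad\text{for all } k\in I_a\,.
$$
The six initial values follow from
$N(0),\ldots,N(7)=1,0,1,1,1,1,2,1$. Further, $N(n+6)=N(n)+1$ for all
$n\ge-6$ except $n=-5$. For $k\in I_a$ and $l\in L_a$ we have $k-l\ge-6$
and $k-l\ne-5$. So the sum increases by $5$ when $k$ increases by~$6$,
which proves the claim.

Let $e$ be the number of $l\in L_a$ with $l+\ve$ odd. By inspection,
$e=3-a$ if $\eta=0$, and $e=a+2$ if $\eta=1$. Using $(\ast\ast)$, we
obtain
$$
(\maltese)\qquad
W(x) \,=\, \sum_{k\in I_a}h_k\,p_k \,+\, (5-e)\,\ka^\bullet+e\,\ka^\circ
\,=\, \sum_{k\in I_a}h_k\,p_k \,+\, 5z+5b^2-eb\,.
$$
Since $h_k\ge k/2$, the first equality shows that $p_k=0$ for all
$k>2W(x)$. Together with \textbf{(4)}, this justifies the first step in
the definition of the map.

\medskip

\noindent\textbf{(6)} \
The rule for $d$ is a bijection between pairs $(\ve,b)$ and integers~$d$.
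The tables show that, as $k$ runs over the elements of $I_a$ with
$k\not\equiv2\pmod3$, the number $h_k$ takes every positive value not
divisible by~$5$ exactly once. As $k$ runs over the remaining elements,
$h_k$ takes every positive value $\equiv\pm a\pmod5$ exactly once. The
parts divisible by $5$ come from $\rho^0$ and~$\rho^1$. Therefore
$(p,\rho^0,\rho^1)\mapsto(\wh\pi,\om)$ is a bijection onto
$\cP\times\cB_a$, and $|\wh\pi|+|\om|=\sum h_kp_k+5z$. Finally,
$$
Q(2b)=20b^2-4(3-a)b,\qquad Q(1-2b)=20b^2-4(a+2)b+2a-1\,.
$$
In both cases $Q(d)=4(5b^2-eb)+(2a-1)\eta$. Now $(\maltese)$ gives
$\|x\|=Q(d)+4|\wh\pi|+4|\om|$.
\end{proof}

\medskip

\subsection{Proof of the fourth correspondence} \
Put $r=2a-1$. Given $(c,d,\wh\pi,\om)$, define $\mu$ as follows.

\begin{enumerate}
\item
Let $\wh\be=D(c,\wh\pi)$. Apply Glaisher's map: replace each part $2^jo$
of $\wh\be$, with $o$ odd, by $2^j$ parts equal to~$o$. Call the
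result~$\ga$, and put $\xi=2\ga\cup4\om$.
\item
Write the parts of $\xi$ divisible by $10$ as $10\rho$, and replace them
by the parts of $J_{10,r}(d,\rho)$.
\item
Split each part of $\xi$ which is $\equiv\pm2r\pmod{20}$ into two equal
parts. Keep the remaining parts of~$\xi$.
\end{enumerate}

\begin{lemma}
The map $(c,d,\wh\pi,\om)\mapsto\mu$ is a bijection from
$\zz\times\zz\times\cP\times\cB_a$ to $\cM_a$, and
$|\mu|=4c^2-2c+Q(d)+4|\wh\pi|+4|\om|$.
\end{lemma}

\begin{proof}
By the uniqueness of binary expansions, Glaisher's map is a bijection
from $\cD$ onto the partitions into odd parts. So
$(c,\wh\pi,\om)\mapsto\xi$ is a bijection onto the partitions into parts
congruent to $0,\,10,\,\pm2,\,\pm6$ or $\pm4a$ modulo~$20$. These parts
fall into three disjoint classes: the multiples of~$10$, the numbers
$\equiv\pm2r\pmod{20}$, and the even numbers $\equiv\pm a\pmod5$.

The third class gives the even parts of an arbitrary $\mu\in\cM_a$. The
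odd numbers $\equiv\pm a\pmod5$ are exactly the numbers
$\equiv\pm r\pmod{10}$, and a partition into such parts is uniquely of
the form $\tau\cup\tau\cup\si$ with $\si\in\cD$. The second class gives
an arbitrary~$\tau$. The first class, together with $d$, gives an
arbitrary $\si=J_{10,r}(d,\rho)$. This proves that the map is a
bijection. Since $5d(d-1)+rd=Q(d)$, we have
$|\mu|=Q(d)+|\xi|=Q(d)+2|\wh\be|+4|\om|$, and
$|\wh\be|=2c^2-c+2|\wh\pi|$.
\end{proof}

\medskip

\subsection{An example}\label{sec:example} \
Let $a=1$ and $\la=(18,13,11,3,1)$, a partition of~$46$. Subtracting
$0,2,4,6,8$ leaves $1,1,7,7,10$. This gives $\al=(11,9,3,1)$ and
$\be=(9,2)$, and then $c=1$ and $\pi=(2,2,1)$.

The monomers are at $1,2,5,6$, and $\ve=1$. We have
$$
y^0=(1,0,-1,-1,-2,-3,-4,-4,\ldots),\qquad
y=(3,2,0,-1,-2,-3,-4,-4,\ldots)\,.
$$
Exchanging the entries on the domino $\{3,4\}$ gives $x=x^{(1)}$. The
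toggles are shown below. The entry just reflected is underlined, and all
entries at positions $i>10$ are equal to~$g_i$.
$$
\begin{array}{c|rrrrrrrrrr|c|c}
i&1&2&3&4&5&6&7&8&9&10&p_k&h_k\\ \hline
x^{(1)}&3&2&-1&0&-2&-3&-4&-4&-5&-5&2&1\\
x^{(2)}& &2&-1&0&-2&\underline{-2}&-4&-4&-5&-5&1&1\\
x^{(3)}& & &-1&0&-2&-2&\underline{-3}&-4&-5&-5&0&2\\
x^{(4)}& & & &0&-2&-2&-3&\underline{-3}&-5&-5&1&3\\
x^{(5)}& & & & &-2&-2&-3&-3&\underline{-4}&-5&0&4
\end{array}
$$
The last row is already frozen, with $\ka=(2)$. Here $b=0$,
$\rho^0=\varnothing$ and $\rho^1=(1)$, so $d=0$, $\wh\pi=(3,1,1)$ and
$\om=(5,1)$.

Finally, $\wh\be=(6,5)$, $\ga=(5,3,3)$ and $\xi=(20,10,6,6,4)$. The parts
$20,10$ are replaced by $J_{10,1}\bigl(0,(2,1)\bigr)=(19,11)$. Thus
$$
\Phi_1(18,13,11,3,1) \,=\, (19,11,6,6,4)\,.
$$
For $n=9$ the two bijections are as follows, with exponents denoting
multiplicities.
$$
\begin{array}{c|ccccc}
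\la&(9)&(8,1)&(7,2)&(6,3)&(5,3,1)\\ \hline
\Phi_1(\la)&(9)&(6,1^3)&(4^2,1)&(1^9)&(4,1^5)\\
\Phi_2(\la)&(7,2)& &(3,2^3)&(3^3)&
\end{array}
$$

\medskip

\subsection{Running time}\label{sec:time} \
Let $|\la|=n$. All partitions which occur have size $O(n)$, and only
$O(n)$ positions of each Maya set need to be stored. Apart from the
toggles, every step and its inverse amounts to sorting and scanning a
list of length~$O(n)$.

We have $W(x)\le n/4$, so in either direction we may take
$K=\lfloor n/2\rfloor+2$. If $x_i>g_i$, then $x_j>g_j$ for all $j\in I_a$
with $j\le i$ and $j\equiv i\pmod2$. Hence $x_i=g_i$ for $i>2W(x)+1$. By
$(\dag)$, one toggle moves this bound to the right by at most~$3$. So
there are $O(n)$ toggles, each acting on $O(n)$ entries. Every diagonal
sum is at most $W(x)$, because $s_{k+2}\le s_k$ and
$W(x)=\sum_{l\in L_a}s_l$. Therefore these entries have absolute
value~$O(n)$. The inverse map passes through the same sequences in the
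opposite order. This finishes the proof of Theorem~\ref{thm:main}. \qed

\bigskip

\section{Final remarks}\label{sec:final}

\subsection{} The Garsia-Milne bijection~\cite{GM} and its shorter
relative~\cite{BZ} alternate sign-reversing involutions until a fixed
point is reached. We know of no polynomial bound on the number of steps.
The proof of Boulet and Pak~\cite{BP} is based on two symmetries of a
generalized Dyson rank, and was extended by Boulet~\cite{Bo} to one
Andrews-Gordon identity for each odd modulus. These proofs do not match
the two kinds of partitions, and~\cite{BP} lists both a direct bijection
and a treatment of the second identity as open problems.
Theorem~\ref{thm:main} supplies both, although not by the method of
ranks.

More recently, Guo, Shen, Liu and Zhi~\cite{GSLZ} obtained a bijection
for the first identity by selecting a perfect matching in the support of
an invertible matrix arising from a Gr\"obner basis. Stanton~\cite{St}
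found a positive expansion of the partial sums of~$(\blacklozenge)$, and
noted that a bijective proof of it would give one for the first identity.

\subsection{} The closest earlier work is that of Corteel~\cite{C}; see
also Foda and Welsh~\cite{FW}. There, cylindric partitions~\cite{GK} are
counted in two ways, as a sum and by Borodin's product formula~\cite{Bor},
and both answers carry an extra factor $P(t)$. Such a factor can be
removed from a bijection by an iteration in the spirit of the involution
principle~\cite{FP}, but the result is no longer direct.

Our second and third correspondences follow the same plan for a different
family of arrays. The second is an instance of Stanley's decomposition of
strict $P$-partitions by linear extensions~\cite{S}. The third uses the
piecewise linear toggles of~\cite{P1}. These are a form of the local rules
with which Langer~\cite{L} proved Borodin's formula bijectively, and they
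were applied to plane partitions with infinite legs by Godar and
Young~\cite{GY}. The even and the odd positions of $x-g$ form a
restricted pair of partitions in the sense of Burge~\cite{Bu}. What we
add is the analysis of toggles on such pairs in Lemma~\ref{lem:toggle},
and the observation that the extra factor they require is already present
on both sides of~$(\blacklozenge)$.

\subsection{} The bijection $\cR_a\to\cA_a\times\cD$ proves an identity of
Rogers~\cite{R}. It is essentially Bressoud's bijection; see~\cite{AE},
and see~\cite{Bd} for its history and for the case $a=2$. The same
identity of Rogers is used in Rosengren's analytic proof~\cite{Ro}
of~$(\blacklozenge)$. The map $J_{M,r}$ is the proof of the Jacobi triple
product identity due to Sylvester and Wright. For this map and for
Glaisher's, see~\cite{P2}; for cores and quotients, see~\cite{JK}.

\subsection{} Once $(\blacklozenge)$ is known, one can get a polynomial
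time bijection by listing both sides in lexicographic order and matching
ranks. That map presupposes the identity, while $\Phi_a$ proves it. In the
other direction, the negative results of Pak~\cite{P3} concern a
restricted class of geometric bijections. We do not claim that $\Phi_a$ is
of this kind: it involves Glaisher's map, and the number of toggles grows
with~$n$.

\subsection{} The natural next problem is Gordon's theorem~\cite{G}, which
extends $(\blacklozenge)$ to all odd moduli; see~\cite{DJ} for its
bijective status. Toggles make sense on a cylinder of any circumference.
However, our first and fourth correspondences are special to the
modulus~$5$, and we have not found substitutes for them. A direct
bijection for larger moduli remains open.

\end{document}
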